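\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rek}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\hphi}{\widehat{\phi}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title{A Test of the Poisson Conjecture for Congruence Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1992 Bogomolny, Georgeot, Giannoni and Schmit, and Bolte, Steil and Steiner, found that the Laplace eigenvalues of arithmetic hyperbolic surfaces seem to follow Poisson statistics rather than those of random matrices. In particular, the spectral form factor should stop growing at a logarithmic time and then remain at the Poisson value. This plateau requires the off-diagonal terms from the trace formula to cancel almost all of the diagonal, and it has been derived only heuristically. We prove it, with the exact constant and a power savings in the level, for $\Gamma_0(N)$ with nebentypus $\chi$. The result is unconditional. It holds for almost all primes $N$ and almost all even $\chi$, at any height $T\ge N^2$, for times between $2\log(NT)$ and $2\log(N^2T)$. We deduce an asymptotic formula for the smoothed number variance in a range where it has Poisson size.
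\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The eigenvalues of a generic hyperbolic surface are expected to be spaced like those of a large random matrix (see \cite{Ru2} for evidence on average over moduli space). Arithmetic surfaces appear to be exceptions. Although their geodesic flow is chaotic, the computations of \cite{BGGS,BSS} led to the conjecture that, at short range, their eigenvalues behave like independent random points. See \cite{Sa2} for a survey.

Little has been proved. Luo and Sarnak \cite{LS} gave lower bounds for an averaged number variance, which show that these spectra are far less rigid than those of random matrices. Rudnick \cite{Ru1} found the variance and a central limit theorem for smooth counting functions on the modular surface, using Peter's work \cite{Pe} on the multiplicities of closed geodesics. His windows are wide enough that only diagonal terms contribute, and there the variance is much smaller than the Poisson value. Bogomolny, Leyvraz and Schmit \cite{BLS} explained heuristically how the Poisson value emerges from the off-diagonal terms. As far as we know, no asymptotic formula has been proved in the Poisson regime for any arithmetic surface. We obtain one in this paper.

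We need some notation. Let $Q$ be large, and let $\cF$ be the set of pairs $(N,\chi)$ in which $N\in(Q,2Q]$ is prime and $\chi$ is an even non-principal character modulo $N$. Thus $|\cF|\asymp Q^2/\log Q$, and we write $\E$ for the mean over $\cF$. Given such a pair, let $\frac14+t_j^2$ be the eigenvalues of the weight zero Maass cusp forms on $\Gamma_0(N)$ with nebentypus $\chi$, counted with multiplicity. Near height $t$ the $t_j$ have mean density $(N+1)t/6$. Fix a smooth $w\ge0$, supported in $[1,2]$ and of integral $1$, and put
\begin{equation}
\av{F}\ :=\ \frac1T\int F(t)\,w\!\left(\frac tT\right)dt,\qquad
\rho_N\ :=\ \av{\frac{(N+1)t}{6}}.
\end{equation}
For $g\in C_c^\infty(\R)$ we study
\begin{equation}
Z_g(t)\ :=\ \sum_j\sum_\pm h(\pm t_j-t),\qquad h(r)\ :=\ \int g(u)e^{iru}\,du .
\end{equation}
If the $t_j$ were a Poisson process, the variance of $Z_g$ would be asymptotic to
\begin{equation}\label{eq:poisson}
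\rho_N\int|h(r)|^2dr\ =\ 2\pi\rho_N\int|g(u)|^2du .
\end{equation}

We say that $g$ is \emph{concentrated at $\tau$} if it is supported in $[\tau-3,\tau+3]$ and $|g^{(i)}|\le C_i$ for all $i\ge0$. The $C_i$ are fixed, and implied constants may depend on them and on $w$. For such $g$, the ratio of $\av{|Z_g|^2}$ to \eqref{eq:poisson} is the smoothed \emph{spectral form factor} at time $\tau$. Throughout we set
\begin{equation}
Y\ :=\ e^{\tau/2},\qquad H\ :=\ \frac{Y}{QT}.
\end{equation}
The diagonal terms contribute about $H$ to the form factor. The Poisson conjecture predicts that the form factor is nevertheless asymptotic to $1$ once $H$ is large.

In \S\ref{sec:recipe} we recall the heuristic of \cite{BLS}, and in \S\ref{sec:main} we state our results. We compute what the heuristic predicts for our surfaces in \S\ref{sec:pred}, and we prove the prediction in \S\ref{sec:NT}. The appendices contain the trace formula and some analytic estimates.

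\subsection{The Heuristic Recipe}\label{sec:recipe}

For the modular surface, the argument of \cite{BLS} can be arranged in four steps.
\begin{enumerate}
\item Use the Selberg trace formula to write $Z_g$ as a sum over traces $n\asymp Y$, weighted by a normalized multiplicity $\alpha(n)$.
\item Replace $\alpha(n)$ by its Fourier series $\sum\beta(a/r)e(an/r)$, ignoring convergence. The coefficient $\beta(a/r)$ is essentially $S(a,a;r)/r^2$, where $S(m,n;r)$ is the Kloosterman sum.
\item Square, average over $t$, and keep only equal frequencies. What remains is a sum of $\beta(a/r)^2$ over small fractions $a/r$.
\item Replace $S(a,a;r)^2$ by its mean over the units $a$ modulo $r$. The resulting Euler product gives exactly the Poisson value.
\end{enumerate}

\subsection{Main Results}\label{sec:main}

Our first result establishes the plateau.

\begin{thm}\label{thm:plateau}
Fix $0<\delta\le1/4$. Suppose that $T\ge Q^2$, that $g$ is concentrated at $\tau$, and that $Q^{\delta}\le H\le Q^{1-2\delta}$. Then
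\begin{equation}
\E\left|\frac{\av{|Z_g|^2}}{2\pi\rho_N}-\int|g(u)|^2du\right|\ \ll_\delta\ Q^{-\delta/25}.
\end{equation}
\end{thm}

\begin{rek}
The absolute value is inside the mean, so this is a statement about individual spectra. For all but a proportion $O(Q^{-\delta/50})$ of the pairs $(N,\chi)$, the Poisson formula holds with error $O(Q^{-\delta/50})$. There is no upper bound on $T$, so the level may grow arbitrarily slowly with the energy.
\end{rek}

The same estimates give the number variance in windows of length about $1/\log T$. We write $e(x)=e^{2\pi ix}$ and $\hphi(\xi)=\int\phi(x)e(-x\xi)dx$.

\begin{thm}\label{thm:variance}
Fix $0<\kappa\le1/2$ and let $Q=T^\kappa$. Let $\phi$ be a real even Schwartz function with ${\rm supp}(\hphi)\subset(-2-4\kappa,\,2+4\kappa)$, and put
\begin{equation}
D(t)\ :=\ \sum_j\sum_\pm\phi\left((\pm t_j-t)\frac{\log T}{2\pi}\right)-\frac{2\pi}{\log T}\,\frac{(N+1)t}{6}\,\hphi(0).
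\end{equation}
As $T\to\infty$, for all but $o(|\cF|)$ pairs $(N,\chi)\in\cF$ we have
\begin{equation}\label{eq:variance}
\av{|D|^2}\ =\ \frac{2\pi\rho_N}{\log T}\left(\int_{|\xi|>2+2\kappa}\hphi(\xi)^2\,d\xi+o(1)\right).
\end{equation}
\end{thm}

For a Poisson process the integral in \eqref{eq:variance} would be over all of $\R$. On this scale, then, the spectrum is rigid at frequencies below $2+2\kappa$, and has exactly the Poisson variance at frequencies between $2+2\kappa$ and $2+4\kappa$.

\subsection{Discussion}

The serious obstacle in the recipe is Step 4. The sum in Step 3 is dominated by fractions with \emph{bounded} numerator, so no average over $a$ is available. One would need an asymptotic formula for $\sum_{r\le x}S(1,1;r)^2/r$. Fouvry and Michel \cite{FM} studied this sum, and its order of magnitude was found only recently (see Jiang and Lau \cite{JL} and Xi \cite{Xi}).

At level $N$ the Chinese remainder theorem turns $S(a,a;r)$ into $S(a\overline N,a\overline N;r)$, so the level supplies the missing average. The price is a second factor, a Kloosterman sum modulo $N$ twisted by $\chi$, which we control by varying $\chi$. We then expand the first factor in Dirichlet characters and take the main term from the principal character. Iwaniec, Luo and Sarnak \cite{ILS} treated the Kloosterman terms in the density of low-lying zeros in this way. They bound the other characters by the Riemann Hypothesis, whereas here the large sieve suffices.

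Steps 2 and 3 also need care, since the answer is smaller than the diagonal by the factor $H$. We use a quantitative form of Peter's theorem \cite{Pe} that $\alpha$ is almost periodic. The formula for $\beta$ and the value of the Euler product go back to \cite{BLS}, and we include short proofs of both.

We do not prove the full Poisson conjecture. Statistics at the scale of the mean spacing involve times $\tau$ of size $NT$, while ours are logarithmic. Our method also gives no asymptotic formula for the modular surface itself, or for a prescribed character such as the principal one.

\section{The Poisson Prediction}\label{sec:pred}

\subsection{Preliminaries}

From now on $T\ge Q^2$. As usual, $\epsilon>0$ is arbitrarily small and may change from line to line, and a star restricts a sum to reduced residues or to primitive characters.

For a non-square discriminant $\Delta$, Zagier's $L$-function is
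\begin{equation}\label{eq:zagier}
\begin{split}
\cL_\Delta(s)\ &=\ \frac{\zeta(2s)}{\zeta(s)}\sum_{q\ge1}\frac{\#\{x\bmod 2q:\ x^2\equiv\Delta \bmod 4q\}}{q^s}\\
&=\ \sum_{du^2=\Delta}\frac{L(s,\chi_d)}{u^{2s-1}}.
\end{split}
\end{equation}
Here $d$ runs over discriminants and $\chi_d$ is the Kronecker symbol; see \cite{Za,SY}. This function is entire. For $n\ge3$ put
\begin{equation}
\alpha(n)\ :=\ \cL_{n^2-4}(1),\qquad \ell_n\ :=\ 2\log\frac{n+\sqrt{n^2-4}}2 .
\end{equation}
Let $\alpha^\sharp(n):=\cL_{(n^2-4)/N^2}(1)$ if $n\equiv\pm2\bmod N^2$, and let $\alpha^\sharp(n):=0$ otherwise. Since $L(1,\chi_{dN^2})=(1-\chi_d(N)/N)L(1,\chi_d)$, comparing terms in \eqref{eq:zagier} gives
\begin{equation}\label{eq:sharp}
0\ \le\ \alpha^\sharp(n)\ \le\ 2\alpha(n).
\end{equation}

The character enters through
\begin{equation}\label{eq:K}
K_\chi(n)\ :=\ \sum_{x+\overline x\equiv n \bmod N}\chi(x)\ =\ \frac1N\sum_{b\bmod N}S_\chi(b)\,e\!\left(\frac{bn}N\right),
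\end{equation}
where $S_\chi(b):=\sum^*_{x\bmod N}\chi(x)e(-b(x+\overline x)/N)$. Note that $K_\chi$ is real and that $S_\chi(0)=0$. We use Weil's bounds $|S_\chi(b)|\le2\sqrt N$ and $S(a,a;r)\ll r^{1/2+\epsilon}$ for $(a,r)=1$. Define
\begin{equation}
P_g(t)\ :=\ 2\sum_{n\ge3}\left(\alpha(n)K_\chi(n)+\alpha^\sharp(n)\right)g(\ell_n)e^{-it\ell_n}.
\end{equation}
The following form of the trace formula is derived in Appendix \ref{ap:trace}.

\begin{lem}\label{lem:trace}
Let $g\in C_c^\infty(\R)$ satisfy $h(r)\ll_A(1+|r|)^{-A}$ on $\R$ for every $A$, and let $g^-(u)=g(-u)$. For $T\le t\le2T$,
\begin{equation}
Z_g(t)\ =\ \frac{N+1}6\int h(r-t)\,r\,dr+P_g(t)+P_{g^-}(-t)+O(\log T).
\end{equation}
In particular, $Z_g=P_g+O(\log T)$ if $g$ is supported in $(0,\infty)$.
\end{lem}

\subsection{The Arithmetic Factor}

We first find the Fourier coefficients of $\alpha$.

\begin{lem}\label{lem:fourier}
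For $\Re(s)\ge2$ and $n\ge3$,
\begin{equation}
\cL_{n^2-4}(s)\ =\ \sum_{r\ge1}\frac{\zeta(2s)}{r^{1+s}}\prod_{p\nmid r}\left(1-\frac1{p^{1+s}}\right)\sums_{a\bmod r}S(a,a;r)\,e\!\left(\frac{an}r\right).
\end{equation}
\end{lem}

\begin{proof}
Put $x=2y-n$. The count in \eqref{eq:zagier} becomes
\[
\#\{y\bmod q:\ y+\overline y\equiv n\}\ =\ \frac1q\sum_{c\bmod q}S(c,c;q)\,e(cn/q).
\]
Write $c/q=a/r$ in lowest terms and $q=rk$. Then $S(c,c;q)=\frac{\varphi(rk)}{\varphi(r)}S(a,a;r)$, and the lemma follows from
\[
\sum_{k\ge1}\frac{\varphi(rk)}{\varphi(r)k^{1+s}}\ =\ \zeta(s)\prod_{p\nmid r}(1-p^{-1-s}).\qedhere
\]
\end{proof}

Taking $s=1$ in the coefficients leads us to define, for $(a,r)=1$,
\begin{equation}\label{eq:beta}
\beta(a/r)\ :=\ \frac{S(a,a;r)}{r^2}\prod_{p\mid r}\left(1-\frac1{p^2}\right)^{-1}\ \ll\ r^{-3/2+\epsilon}.
\end{equation}
This is real. Put
\begin{equation}
f_r(a)\ :=\ r^3\beta(a/r)^2,\qquad \nu(r)\ :=\ \frac1{\varphi(r)}\sums_{a\bmod r}f_r(a).
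\end{equation}
The twisted multiplicativity of Kloosterman sums gives
\begin{equation}\label{eq:twisted}
f_{r_1r_2}(a)\ =\ f_{r_1}(a\overline{r_2})\,f_{r_2}(a\overline{r_1})\qquad\text{for }(r_1,r_2)=1,
\end{equation}
so $\nu$ is multiplicative. The next identity is the source of the Poisson constant.

\begin{lem}\label{lem:local}
For every prime $p$ we have $\nu(p)=1+O(1/p)$ and
\begin{equation}
B_p\ :=\ \sum_{k\ge0}\frac{\nu(p^k)}{p^k}\ =\ 1+\frac{p^2}{(p-1)(p^2-1)}.
\end{equation}
\end{lem}

\begin{proof}
Choose $x,y\in\Z_p^\times$ independently according to Haar measure, and let $\pi_k$ be the probability that $p^k$ divides
\[
x+x^{-1}-y-y^{-1}\ =\ x^{-1}(xy^{-1}-1)(xy-1).
\]
For $k\ge1$, opening the square and evaluating the Ramanujan sum gives
\[
\sums_{a\bmod p^k}S(a,a;p^k)^2\ =\ \varphi(p^k)^2\left(p^k\pi_k-p^{k-1}\pi_{k-1}\right).
\]
Therefore
\begin{equation}\label{eq:nupk}
\frac{\nu(p^k)}{p^k}\ =\ \frac{1-p^{-1}}{(1-p^{-2})^2}\left(\pi_k-\frac{\pi_{k-1}}p\right).
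\end{equation}
We have $\pi_0=1$, and $\pi_1=(2p-4)/(p-1)^2$ for odd $p$. This gives the first claim.

The sum $\sum_{k\ge1}\pi_k$ is the expected valuation of $(xy^{-1}-1)(xy-1)$. Both $xy^{-1}$ and $xy$ are Haar distributed, so this expectation is $2\sum_{k\ge1}1/\varphi(p^k)=2p/(p-1)^2$. Hence
\[
\sum_{k\ge1}\left(\pi_k-\frac{\pi_{k-1}}p\right)\ =\ \frac2{p-1}-\frac1p\ =\ \frac{p+1}{p(p-1)},
\]
and the second claim follows from \eqref{eq:nupk}.
\end{proof}

Since $(1-1/p)B_p=1+1/(p^3-p)$, the products
\begin{equation}
\fc(m)\ :=\ \prod_{p\mid m}\left(1-\frac1p\right)\prod_{p\nmid m}\left(1-\frac1p\right)B_p
\end{equation}
converge and are bounded uniformly in $m$.

\begin{lem}\label{lem:mean}
We have $\sum_{m\ge1}\fc(m)/m^2=\zeta(2)$. If $\psi$ is a primitive character modulo $d$ and $x\ge1$, then
\begin{equation}\label{eq:mean}
\sum_{\substack{r\le x\\(r,m)=1}}\nu(r)\psi(r)\ =\ 1_{d=1}\,\fc(m)x+O(d\,x^{2/3}m^\epsilon).
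\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:local}, the Euler factor of $\sum\fc(m)/m^2$ at $p$ is
\[
\left(1-\frac1p\right)\left(B_p+\frac1{p^2-1}\right)\ =\ \frac{p^2}{p^2-1}.
\]
For \eqref{eq:mean}, write $\nu(r)1_{(r,m)=1}=\sum_{k\mid r}\lambda(k)$. We have $\nu(p)=1+O(1/p)$ and $\nu(r)\ll r^\epsilon$, so $\sum_k|\lambda(k)|k^{-2/3}\ll m^\epsilon$. Also $\sum_k\lambda(k)/k=\fc(m)$. Now use $\sum_{n\le y}\psi(n)=1_{d=1}y+O(d)$.
\end{proof}

\subsection{The Predicted Form Factor}

Let $g$ be concentrated at $\tau$, and put
\begin{equation}
J_t(\eta)\ :=\ \int_0^\infty g(2\log x)\,x^{-2it}e(\eta x)\,dx,\qquad W(\eta)\ :=\ \av{|J_t(\eta)|^2}.
\end{equation}
We prove the following in Appendix \ref{ap:osc}.

\begin{lem}\label{lem:osc}
Let $A,\epsilon>0$ and $T\le t\le 2T$.
\begin{enumerate}
\item We have $J_t(\eta)\ll_A Y(T+Y|\eta|)^{-A}$ unless $T/(20Y)<\eta<4T/Y$.
\item We have $W(\eta)+|\eta W'(\eta)|\ll Y^2/T$.
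\item We have $\int_0^\infty\eta W(\eta)\,d\eta=\frac{\av t}{2\pi}\int|g|^2+O(1)$.
\item If $\eta,\eta'\ll T/Y$ and $Y|\eta-\eta'|\gg T^\epsilon$, then $\langle J_t(\eta)\overline{J_t(\eta')}\rangle\ll_{A,\epsilon}Y^2T^{-A}$.
\end{enumerate}
\end{lem}

In our setting, the first three steps of the recipe lead to
\[
\frac4{N^2}\sum_{(m,r)=1}\beta(m\overline N/r)^2\,|S_\chi(m\overline r)|^2\,W\!\left(\frac m{Nr}\right)
\]
(see Lemma \ref{lem:diag}). Step 4 replaces $|S_\chi|^2$ by $N$ and $r^3\beta^2$ by $\nu(r)$, whose mean value over $r$ prime to $m$ is given by \eqref{eq:mean}. The outcome is the Poisson value.

\begin{lem}\label{lem:pred}
We have
\begin{equation}
\frac4N\sum_{m\ge1}\fc(m)\int_0^\infty W\!\left(\frac m{Nx}\right)\frac{dx}{x^3}\ =\ 2\pi\rho_N\left(\int|g|^2+O(Q^{-1})\right),
\end{equation}
and the $m$th term on the left is $O(QT/m^2)$.
\end{lem}

\begin{proof}
The integral equals $(N/m)^2\int_0^\infty\eta W(\eta)d\eta$. By Lemmas \ref{lem:mean} and \ref{lem:osc}(3), the left side is
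\[
4N\,\frac{\pi^2}6\,\frac{\av t}{2\pi}\int|g|^2+O(N)\ =\ 2\pi\,\frac{N\av t}6\int|g|^2+O(N).\qedhere
\]
\end{proof}

\section{Number Theory}\label{sec:NT}

We now justify the steps of the recipe. For a function $F$ of $N$, $\chi$ and $t$ we write $\|F\|^2:=\E\av{|F|^2}$. We begin with Step 2. Let
\begin{equation}
\alpha_R(n)\ :=\ \sum_{r\le R}\ \sums_{a\bmod r}\beta(a/r)\,e(an/r).
\end{equation}

\begin{lem}\label{lem:trunc}
For $y\ge3$ and $1\le R\le y^{1/2}$,
\begin{equation}
\sum_{3\le n\le y}|\alpha(n)-\alpha_R(n)|^2\ \ll\ yR^{-1+\epsilon}+y^{3/4+\epsilon}.
\end{equation}
In particular, $\alpha$ and $\alpha_R$ have bounded mean square on $[3,y]$.
\end{lem}

\begin{proof}
Let $X=y^{3/4}$. Fix a smooth function $V$ on $[0,\infty)$ which equals $1$ near $0$ and vanishes on $[1,\infty)$, and let $\widetilde V$ be its Mellin transform. Put
\[
\alpha^*(n)\ :=\ \frac1{2\pi i}\int_{(1)}\cL_{n^2-4}(1+s)\widetilde V(s)X^s\,ds .
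\]
Moving the contour to $\Re(s)=-1/2$, we find
\[
\alpha^*(n)-\alpha(n)\ \ll\ X^{-1/2}\int|\cL_{n^2-4}(\tfrac12+iv)|\,(1+|v|)^{-10}dv .
\]
If $n^2-4=dl^2$ with $d$ fundamental, then \eqref{eq:zagier} gives $\cL_{n^2-4}(\frac12+iv)\ll l^\epsilon|L(\frac12+iv,\chi_d)|$. We apply \eqref{eq:HB} for each $l$ and obtain
\[
\sum_{3\le n\le y}|\cL_{n^2-4}(\tfrac12+iv)|^4\ \ll\ y^{2+\epsilon}(1+|v|)^2 .
\]
By Cauchy--Schwarz, $\sum_{n\le y}|\alpha^*(n)-\alpha(n)|^2\ll y^{3/2+\epsilon}/X=y^{3/4+\epsilon}$.

By Lemma \ref{lem:fourier}, $\alpha^*(n)=\sum_r\sum_a^*\beta^*(a/r)e(an/r)$, where
\[
\beta^*(a/r)=\frac{S(a,a;r)}{2\pi i\,r^2}\int_{(1)}\zeta(2+2s)\prod_{p\nmid r}(1-p^{-2-s})\,\widetilde V(s)\left(\frac Xr\right)^sds .
\]
This vanishes for $r\ge X$ by the support of $V$. For $r<X$, moving to $\Re(s)=-1/4$ shows that $\beta^*(a/r)=\beta(a/r)(1+O((r/X)^{1/4}))$. We now apply the additive large sieve \eqref{eq:LSadd} to $\alpha^*-\alpha_R$, using \eqref{eq:beta}. The frequencies with $r\le R$ contribute $O(yX^{-1/2})$ to the sum of squares. A dyadic block $r\asymp R'$ with $R\le R'\le X$ contributes $O((y+R'^2)R'^{-1+\epsilon})$. Minkowski's inequality completes the estimate. For the last assertion, use also the case $R=1$, in which $\alpha_1=1$.
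\end{proof}

The next lemma shows that an error which is small in mean square has little effect on most spectra.

\begin{lem}\label{lem:LS}
Let $Y\le Q^2T$, and let $c_n$ be complex numbers supported on $3\le n\le5Y$ and independent of $(N,\chi)$. Then
\begin{equation}\label{eq:LSfam}
\Big\|\sum_nc_nK_\chi(n)e^{-it\ell_n}\Big\|^2\ \ll\ (\log Q)\sum_n|c_n|^2 .
\end{equation}
For a single $N$, if the $c_n$ are also supported on $n\equiv\pm2\bmod N^2$, then
\begin{equation}\label{eq:LSsparse}
\Big\langle\Big|\sum_nc_ne^{-it\ell_n}\Big|^2\Big\rangle\ \ll\ \sum_n|c_n|^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $U(u)=\sum_{n\equiv u\bmod N}c_ne^{-it\ell_n}$, and let $U_0$ be its mean over $u$ modulo $N$. Since $\chi$ is non-principal, the sum in \eqref{eq:LSfam} equals $\sum_x^*\chi(x)(U(x+\overline x)-U_0)$. By orthogonality, the sum over $\chi$ of its squared modulus is at most
\[
2N\sum_{u\bmod N}|U(u)-U_0|^2\ =\ 2\sums_{b\bmod N}\Big|\sum_nc_ne(bn/N)e^{-it\ell_n}\Big|^2 .
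\]
We average over $t$ using Gallagher's inequality \eqref{eq:gall}. A condition $v<\ell_n\le v+1/T$ confines $n$ to an interval of length $O(Y/T)=O(Q^2)$. We may therefore sum over $N$ and $b$ by the large sieve, and the total is $O(Q^2\sum|c_n|^2)$. Dividing by $|\cF|$ gives \eqref{eq:LSfam}. Such an interval contains $O(1)$ integers $n\equiv\pm2\bmod N^2$, so \eqref{eq:gall} also gives \eqref{eq:LSsparse}.
\end{proof}

From \eqref{eq:sharp} and the last two lemmas we get a preliminary bound. If $g$ is concentrated at $\tau\ge0$ and $H\le Q$, then
\begin{equation}\label{eq:trivial}
\|P_g\|^2\ \ll\ Y\log Q\ =\ QTH\log Q .
\end{equation}

We turn to Step 3. Fix $0<\delta\le1/4$, let $g$ be concentrated at $\tau$, and assume that
\begin{equation}\label{eq:range}
Q^{-\delta}\ \le\ H\ \le\ Q^{1-2\delta}.
\end{equation}
Put $R:=Q^{1-\delta}$ and
\begin{equation}
M(t)\ :=\ 2\sum_{n\ge1}\alpha_R(n)K_\chi(n)\,g(2\log n)\,n^{-2it}.
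\end{equation}
Let $\mathcal R$ be the set of coprime pairs of positive integers $(m,r)$ with $r\le R$ and $mH/8<r\le20mH$.

\begin{lem}\label{lem:diag}
Under \eqref{eq:range} we have $\|P_g-M\|^2\ll QT\cdot Q^{-\delta+\epsilon}$. Moreover, for every $(N,\chi)\in\cF$,
\begin{equation}\label{eq:diag}
\av{|M|^2}\ =\ \frac4{N^2}\sum_{(m,r)\in\mathcal R}\beta(m\overline N/r)^2\,|S_\chi(m\overline r)|^2\,W\!\left(\frac m{Nr}\right)+O(1).
\end{equation}
\end{lem}

\begin{proof}
We have $Y\ge Q^3H$, and so $R\le Y^{1/2}$. Lemma \ref{lem:trunc} gives
\begin{equation}\label{eq:tail}
\sum_{3\le n\le5Y}|\alpha(n)-\alpha_R(n)|^2\ \ll\ Q^{1+\epsilon}T\left(\frac HR+\Big(\frac HQ\Big)^{3/4}\right)\ \ll\ QT\cdot Q^{-\delta+\epsilon}.
\end{equation}
By \eqref{eq:LSfam} we may thus replace $\alpha$ by $\alpha_R$ in $P_g$.

For the terms with $\alpha^\sharp$ we use \eqref{eq:LSsparse}. By \eqref{eq:sharp} and \eqref{eq:beta},
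\[
\alpha^\sharp(n)^2\ \ll\ |\alpha(n)-\alpha_R(n)|^2+R^{1+\epsilon}.
\]
There are $O(Y/Q^2)$ relevant $n$, and $YR^{1+\epsilon}/Q^2\ll QT\cdot Q^{-\delta}$. Together with \eqref{eq:tail}, this shows that these terms are acceptable. Finally, $\ell_n=2\log n+O(n^{-2})$, so replacing $\ell_n$ by $2\log n$ changes the sum by $O(T/Y)=O(1)$. This proves the first claim.

Every $r\le R$ is prime to $N$, and $m/(Nr)\equiv m\overline N/r+m\overline r/N$ modulo $1$. Hence \eqref{eq:K} and Poisson summation give
\[
M(t)\ =\ \frac2N\sum_{r\le R}\ \sum_{\substack{m\in\Z\\(m,r)=1}}\beta(m\overline N/r)\,S_\chi(m\overline r)\,J_t\!\left(\frac m{Nr}\right).
\]
Note that $Y\le T^2$. By Lemma \ref{lem:osc}(1), the pairs outside $\mathcal R$ contribute $O(T^{-A})$. Distinct pairs in $\mathcal R$ give frequencies $\eta,\eta'\ll T/Y$ with
\[
Y|\eta-\eta'|\ \ge\ \frac Y{NR^2}\ \gg\ TQ^{-2+\delta}\ \ge\ T^{\delta/2}.
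\]
By Lemma \ref{lem:osc}(4) the cross terms are negligible, and \eqref{eq:diag} follows.
\end{proof}

It remains to justify Step 4. We treat the two Kloosterman sums in \eqref{eq:diag} in turn.

\begin{lem}\label{lem:chi}
Let $\mathcal B$ be a set of units modulo $N$ whose squares are distinct. For any complex numbers $c_b$,
\begin{equation}
\sum_{\chi\bmod N}\Big|\sum_{b\in\mathcal B}c_b\left(|S_\chi(b)|^2-(N-1)\right)\Big|^2\ \le\ 2N^3\sum_{b\in\mathcal B}|c_b|^2 .
\end{equation}
\end{lem}

\begin{proof}
Opening the square gives
\[
\begin{split}
|S_\chi(b)|^2\ &=\ \sums_{y\bmod N}\chi(y)\,S\big(b(1-y),b(1-\overline y);N\big)\\
&=\ N-1+\sums_{y\not\equiv1}\chi(y)\,S(b^2,2-y-\overline y;N).
\end{split}
\]
The map $y\mapsto2-y-\overline y$ is at most two-to-one. By orthogonality in $\chi$, the left side of the lemma is at most
\[
2N\sum_{v\bmod N}\Big|\sum_bc_bS(b^2,v;N)\Big|^2\ =\ 2N^2\sums_{x\bmod N}\Big|\sum_bc_b\,e(b^2x/N)\Big|^2 .
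\]
Add the term $x=0$ and use orthogonality once more.
\end{proof}

\begin{lem}\label{lem:level}
For $1\le x\le Q$ and $1\le m\le Q$, put
\[
\Sigma_N(x;m)\ :=\ \sum_{r\le x,\ (r,m)=1}f_r(m\overline N).
\]
Then, with $N$ running over the primes in $(Q,2Q]$,
\begin{equation}
\sum_N\big|\Sigma_N(x;m)-\fc(m)x\big|^2\ \ll\ Q^\epsilon x^2\left(Qx^{-1/12}+x\right).
\end{equation}
\end{lem}

\begin{proof}
On the units modulo $r$ we may write
\[
f_r(a)\ =\ \sum_{d\mid r}\ \sums_{\psi\bmod d}\widehat f_r(\psi)\psi(a).
\]
By Parseval and \eqref{eq:beta}, $\sum_\psi|\widehat f_r(\psi)|^2\ll r^\epsilon$. As $N$ is prime to every $r\le x$,
\[
\Sigma_N(x;m)\ =\ \sum_{d\le x}\ \sums_{\psi\bmod d}\gamma_\psi\,\psi(m)\overline\psi(N),\qquad
\gamma_\psi\ :=\sum_{\substack{r\le x,\ d\mid r\\(r,m)=1}}\widehat f_r(\psi).
\]
We divide the sum according to the size of $d$.

If $d=1$ then $\widehat f_r(\psi)=\nu(r)$. By \eqref{eq:mean} this term is $\fc(m)x+O(x^{2/3}Q^\epsilon)$.

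Suppose that $1<d\le x^{1/12}$. Write $r=r_1r_2$ with $r_1\mid d^\infty$ and $(r_2,d)=1$. By \eqref{eq:twisted},
\[
\widehat f_r(\psi)\ =\ \widehat f_{r_1}(\psi)\,\overline\psi(r_2)\,\nu(r_2).
\]
There are $O(Q^\epsilon)$ choices of $r_1\le x$, so \eqref{eq:mean} gives $\gamma_\psi\ll d\,x^{2/3}Q^\epsilon$. For each $N$, these characters together contribute $O(x^{11/12}Q^\epsilon)$.

For larger $d$, Minkowski's inequality gives $\sum^*_{\psi\bmod d}|\gamma_\psi|^2\ll(x/d)^2Q^\epsilon$. By the large sieve \eqref{eq:LSmult}, a dyadic block $d\asymp D$ contributes $O((Q+D^2)x^2D^{-1}Q^\epsilon)$ to the sum of squares over $N$. Summing over the blocks with $x^{1/12}\le D\le x$ proves the lemma.
\end{proof}

We can now prove our main theorem.

\begin{proof}[Proof of Theorem \ref{thm:plateau}]
We may assume that $Q$ is large in terms of $\delta$. Write the sum in \eqref{eq:diag} as $\sum c_{m,r}|S_\chi(m\overline r)|^2$. By \eqref{eq:beta} and Lemma \ref{lem:osc}(2),
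\[
c_{m,r}\ =\ \frac4{N^2}\,\beta(m\overline N/r)^2\,W\!\left(\frac m{Nr}\right)\ \ll\ \frac{TH^2Q^\epsilon}{r^3}.
\]
The terms with a given $m$ therefore contribute $O(Q^{1+\epsilon}T/m^2)$. We discard those with $m>Q^{\delta/2}$, at a cost of $O(QT\cdot Q^{-\delta/2+\epsilon})$. For the remaining $m$ we have $20mH\le R$, so the condition $r\le R$ may be dropped.

Any two remaining pairs satisfy $0<mr'\le20Q^{1-\delta}<N/2$, and likewise for $m'r$. Thus $mr'\equiv\pm m'r\bmod N$ forces $(m,r)=(m',r')$, and the residues $m\overline r$ have distinct squares. We also have $\sum c_{m,r}^2\ll T^2Q^\epsilon/H$. By Lemma \ref{lem:chi} and Cauchy--Schwarz,
\[
\E\Big|\sum c_{m,r}\left(|S_\chi(m\overline r)|^2-(N-1)\right)\Big|\ \ll\ Q^{1+\epsilon}TH^{-1/2}\ \le\ QT\cdot Q^{-\delta/2+\epsilon}.
\]

We are left with
\begin{equation}\label{eq:stieltjes}
(N-1)\sum c_{m,r}\ =\ \frac{4(N-1)}{N^2}\sum_{m\le Q^{\delta/2}}\int_{mH/8}^{20mH}W\!\left(\frac m{Nx}\right)\frac{d\Sigma_N(x;m)}{x^3}.
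\end{equation}
Here $Q^\delta\ll x\ll Q^{1-\delta}$, so Lemma \ref{lem:level} gives
\[
\E\big|\Sigma_N(x;m)-\fc(m)x\big|\ \ll\ xQ^{-\delta/24+\epsilon}.
\]
By Lemma \ref{lem:osc}(2), the function $x^{-3}W(m/(Nx))$ is $O(x^{-3}Y^2/T)$ and its derivative is $O(x^{-4}Y^2/T)$, uniformly in $N$. Integrating by parts, we may replace $d\Sigma_N(x;m)$ by $\fc(m)\,dx$ in \eqref{eq:stieltjes}. The mean absolute error is
\[
\ll\ \frac{Y^2}{QT}\sum_m\frac{Q^{-\delta/24+\epsilon}}{(mH)^2}\ \ll\ QT\cdot Q^{-\delta/24+\epsilon}.
\]
By Lemma \ref{lem:osc}(1) the integrals extend to $(0,\infty)$ with negligible error. Lemma \ref{lem:pred} allows us to complete the sum over $m$ and evaluates it. We conclude that
\begin{equation}\label{eq:Masymp}
\E\Big|\av{|M|^2}-2\pi\rho_N\int|g|^2\Big|\ \ll\ QT\cdot Q^{-\delta/25}.
\end{equation}

In particular $\|M\|^2\ll QT$. For any $F$ we have
\[
\E\big|\av{|F|^2}-\av{|M|^2}\big|\ \le\ \|F-M\|\,\big(\|F-M\|+2\|M\|\big).
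\]
By Lemmas \ref{lem:diag} and \ref{lem:trace}, the estimate \eqref{eq:Masymp} therefore also holds with $P_g$ or $Z_g$ in place of $M$. As $\rho_N\asymp QT$, the theorem follows.
\end{proof}

For Theorem \ref{thm:variance} we also need an upper bound of the right order near the transition $H=1$.

\begin{lem}\label{lem:transition}
Let $g$ be concentrated at $\tau$, and let $Q^{-\delta}\le H\le Q^\delta$. If $Q$ is large in terms of $\delta$, then $\|P_g\|^2\ll QT$, with an implied constant independent of $\delta$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:diag} it suffices to bound $\|M\|^2$. From \eqref{eq:diag}, Weil's bound and Lemma \ref{lem:osc}(2),
\[
\|M\|^2\ \ll\ QTH^2\sum_{H/8<r\le R}\ \sum_{\substack{m\le8r/H\\(m,r)=1}}\E\,\beta(m\overline N/r)^2+O_\delta(1).
\]
For $r\le Q^{1/2}$ the Brun--Titchmarsh inequality gives $\E\,\beta(m\overline N/r)^2\ll\nu(r)/r^3$. By \eqref{eq:mean} and partial summation, these terms contribute
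\[
\ll\ QTH\sum_{r>H/8}\frac{\nu(r)}{r^2}\ \ll\ QT.
\]
By \eqref{eq:beta} the larger $r$ contribute $O(QT\cdot HQ^{-1/2+\epsilon})$, and $H\le Q^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:variance}]
Let $G(u)=\hphi(u/\log T)$. We apply Lemma \ref{lem:trace} to $g=G/\log T$, for which $h(r)=\phi(r\log T/2\pi)$. As $G$ is real and even,
\[
D(t)\ =\ \frac{2\,\Re P_G(t)}{\log T}+O(\log T).
\]
Every $\ell_n$ exceeds $1$, and $\av{e^{-itv}}\ll_A T^{-A}$ for $|v|\ge1$. Hence $\av{P_G^2}=O(1)$, and
\begin{equation}\label{eq:real}
\av{(2\,\Re P_G)^2}\ =\ 2\av{|P_G|^2}+O(1).
\end{equation}

Choose a real smooth $\omega$, supported in $[-1,1]$, with $\sum_{k\in\Z}\omega(u-k)=1$. Put $g_k(u)=G(u)\omega(u-k)$. By the same decay,
\[
\av{|P_G|^2}\ =\ \sum_{k\ge1}\ \sum_{|k'-k|\le2}\Re\av{P_{g_k}\overline{P_{g_{k'}}}}+O(1).
\]
Each summand equals $\frac14\langle|P_{g_k+g_{k'}}|^2\rangle-\frac14\langle|P_{g_k-g_{k'}}|^2\rangle$, and $g_k\pm g_{k'}$ is concentrated at $k$. Let $H_k=e^{k/2}/(QT)$. By the hypothesis on the support of $\hphi$, if $\delta$ is small and $T$ is large then $H_k\le Q^{1-2\delta}$ whenever $g_k\ne0$. We distinguish three ranges.

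The $k$ with $H_k<Q^{-\delta}$ contribute $O(QT\cdot Q^{-\delta}\log Q)$ in mean absolute value, by \eqref{eq:trivial}. There are $O(\delta\log T)$ indices with $Q^{-\delta}\le H_k<Q^\delta$, and by Lemma \ref{lem:transition} each contributes $O(QT)$. For the remaining $k$, those with $k\ge(2+2\kappa+2\kappa\delta)\log T$, we use \eqref{eq:Masymp} in its form for $P_g$. Up to a mean error $O(QT\cdot Q^{-\delta/25}\log T)$, they contribute
\[
2\pi\rho_N\sum_{H_k\ge Q^\delta}\int g_k\,G\ =\ 2\pi\rho_N\log T\left(\int_{2+2\kappa}^\infty\hphi(\xi)^2d\xi+O(\delta)\right).
\]
Letting $T\to\infty$ and then $\delta\to0$, we obtain
\[
\E\left|\frac{\av{|P_G|^2}}{2\pi\rho_N\log T}-\int_{2+2\kappa}^\infty\hphi(\xi)^2d\xi\right|\ \longrightarrow\ 0 .
\]
The term $O(\log T)$ in $D(t)$ is negligible by Cauchy--Schwarz. Since $\hphi$ is even, \eqref{eq:real} and Markov's inequality give \eqref{eq:variance}.
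\end{proof}

\appendix

\section{Selberg Trace Formula}\label{ap:trace}

We prove Lemma \ref{lem:trace}. The even function $h_t(r)=h(r-t)+h(-r-t)$ corresponds to $g_t(u)=g(u)e^{-itu}+g(-u)e^{itu}$. The group $\Gamma_0(N)$ has covolume $(N+1)\pi/3$, at most four elliptic points, and two cusps, both singular for $\chi$. The trace formula \cite{He} therefore reads
\begin{equation}\label{eq:STF}
\begin{split}
\sum_jh_t(t_j)\ =\ &\frac{N+1}{12}\int h_t(r)\,r\tanh(\pi r)\,dr+\sum_{\{\gamma\}}\frac{\chi(\gamma)\,\ell(\gamma_0)\,g_t(\ell(\gamma))}{2\sinh(\ell(\gamma)/2)}\\
&+\frac1{4\pi}\int h_t(r)\frac{\Phi'}\Phi\Big(\frac12+ir\Big)dr\\
&+O\Big(|h_t(0)|+\int|h_t(r)|\log(2+|r|)\,dr\Big).
\end{split}
\end{equation}
Here $\gamma$ runs over the hyperbolic conjugacy classes, $\ell(\gamma)$ is the length of the associated geodesic, and $\gamma_0$ is the underlying primitive class. The error term contains the elliptic and parabolic contributions. The scattering determinant is (see \cite{Hu})
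\[
\Phi(s)\ =\ -\pi N^{-2s}\,\frac{\Gamma(s-\frac12)^2}{\Gamma(s)^2}\,\frac{L(2s-1,\chi)L(2s-1,\overline\chi)}{L(2s,\chi)L(2s,\overline\chi)},
\]
so there is no residual spectrum. By the functional equation and the classical zero-free region, $\frac{\Phi'}{\Phi}(\frac12+ir)$ is $O(\log(N|r|))$ for $|r|\ge1$ and $O(N)$ for $|r|\le1$. The last two terms of \eqref{eq:STF} are thus $O(\log T)$. By the decay of $h$, the first term is $\frac{N+1}6\int h(r-t)r\,dr+O(1)$.

The hyperbolic sum equals the corresponding sum for ${\rm PSL}_2(\Z)$, with $\chi(\gamma)$ replaced by the character of the induced representation. That character is the sum of $\chi(x)$ over the lines in $\mathbb F_N^2$ fixed by $\gamma$, where $x$ is the eigenvalue on the line. For $\gamma$ of trace $n$, it is $K_\chi(n)+N$ if $\gamma\equiv\pm I\bmod N$, and $K_\chi(n)$ otherwise.

The classes of trace $n\ge3$ correspond to the classes of binary quadratic forms of discriminant $n^2-4$, and they have length $\ell_n$ (see \cite{Sa1,SY}). Write $n^2-4=du^2$. By the class number formula, the classes whose form has content $u$ satisfy
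\[
\sum\frac{\ell(\gamma_0)}{2\sinh(\ell_n/2)}\ =\ \frac{2L(1,\chi_d)}u .
\]
Moreover, $\gamma\equiv\pm I\bmod N$ if and only if $N\mid u$. By \eqref{eq:zagier}, the total weight of the trace $n$ is $2\alpha(n)K_\chi(n)+2\alpha^\sharp(n)$. This proves the first assertion of the lemma. For the second, note that $P_{g^-}=0$ and that all moments of $h$ vanish. \qed

\section{Mean Value Estimates}

We state the standard inequalities used in \S\ref{sec:NT}. Let $\mathcal I$ be an interval of length $y\ge1$. The large sieve \cite[Chapter 7]{IK} gives
\begin{equation}\label{eq:LSadd}
\sum_{n\in\mathcal I}\Big|\sum_{r\le R}\ \sums_{a\bmod r}c_{a/r}\,e(an/r)\Big|^2\ \ll\ (y+R^2)\sum|c_{a/r}|^2
\end{equation}
and
\begin{equation}\label{eq:LSmult}
\sum_{n\in\mathcal I}\Big|\sum_{d\le D}\ \sums_{\psi\bmod d}c_\psi\,\psi(n)\Big|^2\ \ll\ (y+D^2)\sum|c_\psi|^2,
\end{equation}
together with the dual inequalities. For finitely many real frequencies $\lambda_n$, Gallagher \cite[Lemma 1]{Ga} proved that
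\begin{equation}\label{eq:gall}
\frac1T\int_{-2T}^{2T}\Big|\sum_nc_ne^{-it\lambda_n}\Big|^2dt\ \ll\ T\int_{\R}\Big|\sum_{v<\lambda_n\le v+1/T}c_n\Big|^2dv .
\end{equation}
Finally, with $d$ running over fundamental discriminants, Heath-Brown \cite[Theorem 2]{HB} proved that
\begin{equation}\label{eq:HB}
\sum_{|d|\le D}|L(\tfrac12+iv,\chi_d)|^4\ \ll\ \big(D(1+|v|)\big)^{1+\epsilon}.
\end{equation}

\section{Oscillatory Integrals}\label{ap:osc}

We prove Lemma \ref{lem:osc}. Put $F(x)=g(2\log x)x^{-2it}$, which is supported on $e^{-3/2}Y\le x\le e^{3/2}Y$.

(1) The phase $2\pi\eta x-2t\log x$ has derivative $2\pi(\eta-t/(\pi x))$. On the support of $F$ we have $T/(15Y)\le t/(\pi x)\le3T/Y$. Outside the stated range of $\eta$, the derivative therefore has size $\gg(T+Y|\eta|)/Y$. For $i\ge2$ the $i$th derivative is $O(T/Y^i)$. Repeated integration by parts gives the bound.

(2) By Plancherel's formula for the Mellin transform,
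\[
\int_\R|J_t(\eta)|^2dt\ =\ \pi\int_0^\infty|g(2\log x)|^2x\,dx\ \ll\ Y^2,
\]
so $W(\eta)\ll Y^2/T$. Let $\widetilde J_t$ be the integral $J_t$ formed with $2g'$ in place of $g$. Integration by parts gives $\eta J_t'(\eta)=(2it-1)J_t(\eta)-\widetilde J_t(\eta)$. Hence
\[
\eta\frac d{d\eta}|J_t|^2\ =\ -2|J_t|^2-2\,\Re\big(\widetilde J_t\overline{J_t}\big),
\]
and the bound for $\eta W'(\eta)$ follows by Cauchy--Schwarz.

(3) By Plancherel's formula for the Fourier transform,
\[
\int_\R\eta|J_t(\eta)|^2d\eta\ =\ -\frac1{2\pi i}\int_0^\infty F'(x)\overline{F(x)}\,dx\ =\ \frac t{2\pi}\int|g(u)|^2du+O(1).
\]
By part (1), the range $\eta<0$ contributes $O(1)$.

(4) Write the product as a double integral over $x$ and $x'=xe^v$. Averaging over $t$ gives
\[
\int_\R\widehat w\Big(-\frac{Tv}\pi\Big)e^v\int_0^\infty g(2\log x)\overline{g(2\log x+2v)}\,e\big((\eta-\eta'e^v)x\big)\,x\,dx\,dv .
\]
The range $|v|\ge T^{\epsilon/2-1}$ contributes $O(Y^2T^{-A})$ by the decay of $\widehat w$. In the remaining range $Y|\eta-\eta'e^v|\gg T^\epsilon$, and repeated integration by parts in $x$ gives the same bound. \qed

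\end{document}
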